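\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\hol}{\mathrm{hol}}
\newcommand{\Sk}{\mathcal{S}_q(\Sigma)}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}

\title{\bf Holonomy and theta functions \\ for skein algebras of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
\textsc{Abstract}. The skein algebra of a punctured surface embeds in quantum tori indexed by ideal triangulations, and its cluster structure comes from these charts. A closed surface has no ideal triangulation. We show that measured foliations can take their place. To each foliation with three-pronged singularities and no saddle connection we attach a holonomy map, which embeds the skein algebra in a completed quantum torus, and we prove that these maps are related by explicit wall-crossing formulas. We deduce that the skein algebra is exactly the algebra of global functions on this atlas, and that the bracelets are its theta functions and form its atomic basis. This is Fock--Goncharov duality for closed surfaces. We also prove that every coefficient of the holonomy of a bracelet is the character of a representation of $\mathrm{SU}(2)$, which is the strong positivity conjecture of Gaiotto--Moore--Neitzke for these surfaces.
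\end{quote}

\section{Introduction}

Let $\Sigma$ be a closed connected oriented surface of genus $g\geq 2$. The Kauffman bracket skein algebra $\Sk$ quantizes the $\mathrm{SL}_2(\mathbb{C})$-character variety of $\Sigma$ \cite{Tur}. It has a basis $(T_\beta)$ indexed by multicurves, the bracelets basis, obtained by applying Chebyshev polynomials to simple closed curves \cite{Thu}.

The main tools for computing in skein algebras need a hole in the surface. Once a disk is removed, the holonomy map of Faitg \cite{Fai} identifies the stated skein algebra with the algebra $\mathcal{L}_{g,n}$ of combinatorial quantization. Once there is a puncture, every ideal triangulation gives an embedding in a quantum torus \cite{BW}. These embeddings are the charts of a cluster atlas. Fock and Goncharov \cite{FG} conjectured that such an atlas determines a canonical basis of its algebra of global functions, made of the extremal elements which are positive in every chart. For surfaces with marked points, the bracelets are indeed positive in every chart \cite{CKKO}, and they are the theta functions of \cite{GHKK,DM}, as shown in \cite{Bou,MQ}. Gaiotto, Moore and Neitzke \cite{GMN} made a finer prediction: each coefficient of a bracelet in a chart records the spins of a space of framed BPS states, so it should be a character of $\mathrm{SU}(2)$.

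For closed surfaces these statements have lacked the charts in which to formulate them. In \cite[\S 6]{Fai} the disk is glued back only at the level of a representation. Pants decompositions give embeddings in localized quantum tori \cite{DS}, but these have rational coefficients. The positivity of the structure constants of the bracelets basis, conjectured in \cite{Thu}, was recently proved for closed surfaces in \cite{Pos} by a route which relies on Queffelec's theorem on the bands basis \cite{Que} instead of cluster theory.

In this paper we construct the missing charts and carry out the program on closed surfaces. Triangulations are replaced by measured foliations, and Laurent polynomials by series. There are three main results.
\begin{itemize}
\item The skein algebra is the algebra of global functions on this atlas (Theorem \ref{thDuality}).
\item The bracelets are theta functions, that is sums over broken lines (Theorem \ref{thTheta}). They form the atomic basis (Corollary \ref{corAtomic}).
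\item In every chart, every coefficient of a bracelet is the character of a representation of $\mathrm{SU}(2)$ (Theorem \ref{thTheta}). In particular it is a nonnegative, symmetric Laurent polynomial whose even and odd parts in $q^2$ are unimodal.
\end{itemize}

Section \ref{secPrelim} collects what we need about flat structures on $\Sigma$. In section \ref{secDiagram} we define the states of a link relative to a foliation, and their weights. The leaves are dense, so a link has infinitely many states, but only finitely many lie in a given homology class.

In section \ref{secHol} the sum over states defines the holonomy map. It is a morphism of algebras (Theorem \ref{thHol}, whose diagrammatic proof is postponed to the appendix). We then compute how it jumps when the foliation acquires a saddle connection or a cylinder (Theorem \ref{thWall}).

Section \ref{secBracelets} contains the main results. To compute the coefficient of a monomial, we move the foliation along a straight line in the direction of that monomial. Each wall met on the way contributes a character of $\mathrm{SU}(2)$. The line converges to a multicurve $\gamma$, and near $\gamma$ the monomial detects the bracelet $T_\gamma$. Finally, section \ref{secPA} points out that a generic pseudo-Anosov map acts monomially in its own chart.

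\begin{remark}
The local rules of section \ref{secDiagram} are those of the $q$-nonabelianization map of Neitzke and Yan \cite{NY}, which builds on \cite{BW,Gab}; here we must make sense of them for dense leaves. The shape of the wall-crossing formula is the one predicted in \cite{KS,GMN}, and its factors correspond to the Donaldson--Thomas invariants of \cite{BS,Hai}. Lemma \ref{lemWalls} is a special case of the analysis in \cite{MZ}. Broken lines, and their use in propagating positivity and unimodality, come from \cite{GHKK,DM}. We recover the positivity of the structure constants, but that statement is not new \cite{Pos}.
\end{remark}

\section{Preliminaries}\label{secPrelim}

\subsection{Skein algebra and bracelets}

The algebra $\Sk$ is the $\ZZ[q^{\pm1}]$-module spanned by framed links in $\Sigma\times\RR$, modulo the relations $L_\times=qL_0+q^{-1}L_\infty$ and $L\sqcup\bigcirc=-(q^2+q^{-2})L$. In a product, the first factor is on top. The coordinate $h$ on $\RR$ is the height.

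A multicurve is written $\beta=\sum_j k_j\beta_j$, where $k_j\geq1$ and the $\beta_j$ are disjoint, essential, pairwise non-isotopic simple closed curves. Its bracelet is $T_\beta=\prod_jT_{k_j}(\beta_j)$, where $T_k(x+x^{-1})=x^k+x^{-k}$. The bracelets, including $T_\varnothing=1$, form a basis of $\Sk$. The geometric intersection number is denoted by $i(\cdot,\cdot)$.

Let $R_j$ be the irreducible representation of $\mathrm{SU}(2)$ of dimension $j$, with character $\sum_{r=1}^jq^{2(j+1-2r)}$. We denote by $\mathbb{L}\subset\mathbb{N}[q^{\pm2}]$ the semiring of characters of finite dimensional representations of $\mathrm{SU}(2)$, zero included.

\subsection{Flat structures}

A \emph{flat structure} $\omega$ is an oriented atlas of coordinates $(u,t)$ on the complement of a finite set $Z\subset\Sigma$, with transition maps $(u,t)\mapsto\pm(u,t)+\mathrm{const}$ and cone angle $3\pi$ at each point of $Z$. In other words it is a holomorphic quadratic differential with simple zeros. The lines $t=\mathrm{const}$ form the horizontal measured foliation $\mathcal{F}$, and the lines $u=\mathrm{const}$ form the vertical one, $\mathcal{G}$. Leaves and saddle connections are horizontal unless we say otherwise. Three prongs leave each zero.

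We call $\omega$ \emph{admissible} if it has no saddle connection. Then no leaf is closed, and we count a zero with its three prongs as a single leaf, a \emph{tripod}.

Let $\pi:\tS\to\Sigma$ be the double cover, branched over $Z$, on which $du$ and $dt$ are globally defined. Let $H$ be the anti-invariant part of $H_1(\tS;\ZZ)$. The intersection pairing is nondegenerate on $H\otimes\RR$. We put
\[ \Lambda=\{m\in H \mid m\cdot H\subset2\ZZ\},\qquad P(m)=\int_mdu,\qquad Q(m)=\int_mdt,\qquad m^\vee(a)=a\cdot m. \]
An element of $H$ which is congruent modulo $2$ to the preimage of a closed curve lies in $\Lambda$, because $\pi_*H=0$. If $e$ is a saddle connection or a closed leaf, $\hat e\in2H$ denotes twice its preimage, oriented by $du>0$. Thus $\hat e\cdot m\in4\ZZ$ for $m\in\Lambda$.

If $\omega$ is admissible, the components of a multicurve can be realized by disjoint simple curves transverse to $\mathcal{F}$ (see \cite[Expos\'e 5]{FLP}). One obtains them by pushing the flat geodesics off the zeros, where a geodesic always passes between two different sectors. For a transverse curve $\kappa$, let $n_\kappa\in\Lambda$ be its preimage oriented by $dt>0$. Then $Q(n_\kappa)=2\,i(\mathcal{F},\kappa)$.

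\begin{lemma}\label{lemIndep}
If $\kappa_1,\dots,\kappa_r$ are disjoint, essential, pairwise non-isotopic transverse curves, the classes $n_{\kappa_j}$ are linearly independent.
\end{lemma}
\begin{proof}
Each complementary component has negative Euler characteristic. It contains a zero by the Poincar\'e--Hopf formula, so its preimage is connected. Suppose that $\sum a_jn_{\kappa_j}$ bounds a $2$-chain, with multiplicities $x,y$ on the two sides of $\kappa_j$. The two lifts of $\kappa_j$ give $a_j=x-y$ and $a_j=y-x$.
\end{proof}

We call the vertical foliation $\mathcal{G}$ \emph{good} if it is uniquely ergodic and has no vertical saddle connection. For any $\omega$ and almost every $c\in\RR$, the sheared structure $(u-ct,t)$ has a good vertical foliation \cite{KMS}. Shearing does not change $\mathcal{F}$. We use the following known theorem; see \cite{GM} for the first parametrization and \cite{Mir,CF} for the second.

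\begin{theorem}\label{thCoord}
Fix a good $\mathcal{G}$. The flat structures with vertical foliation $\mathcal{G}$, taken up to isotopy, all have the same $\tS$ and the same $P$. They are parametrized homeomorphically by their horizontal foliation $\mathcal{F}\in\mathcal{MF}(\Sigma)\setminus\RR_{\geq0}\mathcal{G}$, and also by their class $Q$, which ranges over the half-space
\[ \mathcal{K}=\{Q\in\mathrm{Hom}(H,\RR)\mid A(Q)>0\},\qquad A(Q)=\int_{\tS}du\wedge dt=2\,i(\mathcal{F},\mathcal{G}). \]
\end{theorem}

We write $\mathcal{F}_Q$ for the foliation corresponding to $Q$. The function $A$ is linear and $A(m^\vee)=-P(m)$.

\begin{lemma}\label{lemLattice}
The map $m\mapsto\mathcal{F}_{m^\vee}$ is a bijection from $\{m\in\Lambda\mid P(m)<0\}$ to the set of nonempty multicurves. Its inverse sends $\gamma=\sum\eta_ic_i$ to $m_\gamma=\sum\eta_im_i$, where $m_i$ is the preimage of the core $c_i$ of the $i$-th cylinder, oriented by $du<0$.
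\end{lemma}
\begin{proof}
If $Q=m^\vee$, the periods of $dt$ are rational, so $\Sigma$ is a union of cylinders. If their heights are $\eta_i$, then $Q=\sum\eta_im_i^\vee$, whence $m=\sum\eta_im_i$. An arc crossing the $i$-th cylinder between two zeros lifts to a class $a\in H$ with $2\eta_i=a\cdot m$, so $\eta_i\in\ZZ$. Conversely $\sum\eta_im_i\in\Lambda$ when the $\eta_i$ are integers.
\end{proof}

\subsection{The completed quantum torus}

Let $\widehat{\mathbb{T}}_\omega$ be the algebra of series $\sum_{m\in\Lambda}a_mX^m$, with $a_m\in\ZZ[q^{\pm1}]$, whose support contains only finitely many $m$ with $P(m)\leq C$, for each $C$. The product is
\[ X^aX^b=q^{a\cdot b/2}X^{a+b}. \]

\section{Diagrammatic description of the holonomy}\label{secDiagram}

Fix an admissible $\omega$. Let $L\subset\Sigma\times\RR$ be a link, with vertical framing, whose projection is a diagram avoiding $Z$. A \emph{turning point} is a critical point of $t$ on $L$. A \emph{segment} is an arc of a leaf, placed at constant height, which joins a point of $L$ either to $Z\times\RR$ (a \emph{detour}) or to another point of $L$ (an \emph{exchange}).

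We call $L$ \emph{generic} if the following conditions hold.
\begin{itemize}
\item Turning points are nondegenerate and $dh\neq0$ there.
\item The slopes $dh/dt$ at the two ends of an exchange are different.
\item The points of $L$ over a tripod have distinct heights.
\item Each leaf carries at most one object which is a zero, a turning point, a crossing or an exchange.
\end{itemize}
These are countably many conditions whose failure has codimension one, so generic links are dense. A generic link has finitely many segments of bounded length.

\begin{definition}
A state of $L$ consists of a finite set $E$ of segments and a sign $s=\pm$ on $L$, which changes exactly at the turning points and at the endpoints of the segments of $E$. At such an endpoint, facing along the segment, we require $s=-$ on the left and $s=+$ on the right.
\end{definition}

Orient the preimage of $L$ in $\tS$ by $s\,dt>0$. Orient the preimage of each segment of $E$ by $du>0$ and give it multiplicity $2$. The rule on signs says that the result is a cycle $\xi$, and we identify the state with it. Its class $[\xi]$ lies in $\Lambda$. If $|E|$ is the total length of the segments, then
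\begin{equation}\label{eqLength}
P([\xi])\geq4|E|-2\int_L|du|.
\end{equation}

The \emph{writhe} $w(\xi)$ is the sum of the following terms.
\begin{itemize}
\item Each crossing of $L$ contributes $+1$ if the upper and lower strands of $\xi$ form a positive basis, and $-1$ otherwise.
\item Each point $x$ of $L$ above an interior point of a segment of $E$ contributes $-2\bar s(x)$, and each point below contributes $2\bar s(x)$. Here $\bar s(x)$ is the mean of the values of $s$ on the two sides of $x$.
\item Each pair of detours of $E$ on different prongs of one zero contributes $-2$ if the prong of the lower one follows that of the upper one counterclockwise, and $+2$ otherwise.
\end{itemize}

\begin{lemma}\label{lemWrithe}
Suppose that over some region $\xi$ splits into an upper part $\xi^+$ and a lower part $\xi^-$. The terms of $w(\xi)$ over this region which involve both parts add up to $\frac12\,\xi^+\cdot\xi^-$.
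\end{lemma}
\begin{proof}
At transverse intersections away from $Z$ this is the definition. A detour lifts to a line of multiplicity $2$ through a point of angle $6\pi$. Two such lines on different prongs cross there, with intersection number $\mp4$. If they are on the same prong, push the longer one to its left. It then misses the shorter one and meets the two lifts of $L$ on opposite sides of the point where $s$ changes. This gives the mean $\bar s$.
\end{proof}

For an exchange $e$ with endpoints at $u_1<u_2$, let $\epsilon(e)=\sgn\frac{d}{dt}(h_1-h_2)$. For a turning point $x$, let $\tau=\sgn\big(\frac{dh}{du}\frac{d^2t}{du^2}\big)$, and put $\nu(x)=1$ if $\xi$ passes through $x$ with $du<0$ and $\nu(x)=-q^{2\tau}$ otherwise. None of this depends on the chart. The \emph{weight} of the state is
\[ \mathrm{wt}(\xi)=q^{w(\xi)}\prod_{\text{exchanges }e\in E}\epsilon(e)\,(q^2-q^{-2})\prod_{\text{turning points }x}\nu(x). \]

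\section{Holonomy and wall-crossing}\label{secHol}

\subsection{Holonomy of a link}

\begin{definition}
The holonomy of a generic link $L$ is $\hol_\omega(L)=\sum_\xi\mathrm{wt}(\xi)X^{[\xi]}$, where $\xi$ runs over the states of $L$.
\end{definition}

By \eqref{eqLength} this series belongs to $\widehat{\mathbb{T}}_\omega$.

\begin{theorem}\label{thHol}
Holonomy defines a morphism of algebras $\hol_\omega:\Sk\to\widehat{\mathbb{T}}_\omega$. The series $\hol_\omega(x)$ depends only on the leaves of $\omega$.
\end{theorem}
\begin{proof}
See the appendix.
\end{proof}

For a transverse curve $\kappa$, the class $n_\kappa$ is the unique point of the support of $\hol_\omega(\kappa)$ where $Q$ is maximal. So it depends only on the isotopy class of $\kappa$.

\begin{lemma}\label{lemSupport}
Let $\beta=\sum k_j\beta_j$ be a multicurve. Put $n_j=n_{\beta_j}$ and $n=\sum_j n_j$.
\begin{enumerate}
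\item For each simple closed curve $\kappa$, the support of $\hol_\omega(T_\beta)$ satisfies $m\cdot n_\kappa\geq-2\,i(\beta,\kappa)$.
\item We have $\hol_\omega(T_\beta)=\prod_j(X^{k_jn_j}+X^{-k_jn_j})$ plus terms $X^m$ with $m\cdot n>0$.
\end{enumerate}
In particular the constant term of $\hol_\omega(T_\beta)$ is $0$ if $\beta\neq\varnothing$.
\end{lemma}
\begin{proof}
A segment oriented by $du>0$ crosses a curve oriented by $dt>0$ positively.

1. Take $\kappa$ transverse and $\beta_j$ in minimal position with it. Every state $\xi$ of $\beta_j$ then satisfies $\xi\cdot n_\kappa\geq-2\,i(\beta_j,\kappa)$, and $T_{k_j}$ has degree $k_j$.

2. Take the $\beta_j$ transverse and disjoint, and represent $n$ by their preimages pushed slightly in the direction of increasing $u$. This cycle misses the preimage of $\beta_j$, and it meets the preimage of every segment of $\beta_j$. So $\xi\cdot n>0$ for every state with $E\neq\varnothing$. The two states with $E=\varnothing$ contribute $X^{n_j}+X^{-n_j}$, and $n_j\cdot n_{j'}=0$ for all $j,j'$.

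The last claim follows from Lemma \ref{lemIndep}.
\end{proof}

\subsection{Changing the flat structure}

A \emph{wall point} is a non-admissible $\omega$ such that $\ker Q\subset H$ has rank one. We denote by $\delta$ the generator of this kernel with $P(\delta)>0$. The classes of all saddle connections and closed leaves are positive multiples of $\delta$. A prong is \emph{free} if it is not a saddle connection.

\begin{lemma}\label{lemWalls}
At a wall point, each connected component of the union $\Gamma$ of the saddle connections is either a single edge joining two zeros, or a cycle of one or two edges which bounds a cylinder.
\end{lemma}
\begin{proof}
Call a component of $\Sigma\setminus\Gamma$ trivial if $\pi$ is a trivial cover over it. A linear relation between the classes $\hat e$ is the boundary of an anti-invariant $2$-chain, and such a chain vanishes over the nontrivial components. Hence the number of edges exceeds the number of trivial components by at most $1$.

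For a boundary circle $b$ of a neighborhood of $\Gamma$, put $\lambda_b=1/r$ if $b$ bounds a trivial component with $r$ boundary circles, and $\lambda_b=0$ otherwise. A component of $\Gamma$ with $v$ vertices, of genus $g_0$ as a ribbon graph, contributes
\[ d=v+2g_0-2+\sum_b(1-\lambda_b) \]
to the count, and $\sum d\leq1$. We have $\lambda_b=0$ if $\pi$ is nontrivial over $b$, and this happens for some $b$ when $v$ is odd. We have $\lambda_b\leq\frac12$ if all the corners of $b$ are odd multiples of the straight angle, because $du$ then has a nonzero integral on $b$.

It follows that $d\geq2$ if $v\geq3$ or $g_0\geq1$. The remaining graphs are a loop ($d=\frac12$), an edge ($d\geq\frac12$), a cycle of two edges with its free prongs on the same side ($d\geq\frac12$) or on opposite sides ($d=2$), a theta graph or a dumbbell ($d=\frac32$), and a loop with an edge attached ($d\geq1$). In the last case the loop bounds a cylinder whose other boundary lies in a second component of $\Gamma$, so $\sum d>1$.
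\end{proof}

Let $\Psi\in1+X\mathbb{Q}(q)[[X]]$ be defined by $\Psi(q^2X)=(1+X)\Psi(q^{-2}X)$. At a wall point we put
\[ U=\prod_e\Psi(X^{\hat e})\,\prod_c\Psi(-q^2X^{\hat c})^{-1}\Psi(-q^{-2}X^{\hat c})^{-1}, \]
where $e$ runs over the saddle connections joining distinct zeros and $c$ over the cylinders. Let $U_m$ be obtained from $U$ by replacing each $X^a$ with $q^{a\cdot m/2}X^a$. Then
\begin{equation}\label{eqAd}
UX^mU^{-1}=\sum_ag_aX^{m+a},\qquad\text{where}\quad\sum_ag_aX^a=U_m/U_{-m}.
\end{equation}
Put $j_e=|\hat e\cdot m|/4$ and $j_c=|\hat c\cdot m|/4$, and define
\[ \sum_aF_{m,a}X^a=\prod_e\prod_{r=1}^{j_e}\big(1+q^{2(j_e+1-2r)}X^{\hat e}\big)\prod_c\prod_{r=1}^{j_c}\prod_\pm\big(1-q^{2(j_c+1-2r)\pm2}X^{\hat c}\big)^{-1}. \]
The factors are the graded characters of the exterior algebra of $R_{j_e}$ and of the symmetric algebra of $R_2\otimes R_{j_c}$. Therefore $F_{m,a}\in\mathbb{L}$. By \eqref{eqAd},
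\begin{equation}\label{eqHalo}
U^{\sigma}X^mU^{-\sigma}=\sum_aF_{m,a}X^{m+a},\qquad\sigma=\sgn(\delta\cdot m).
\end{equation}

\begin{theorem}\label{thWall}
Let $x\in\Sk$ and $C\in\RR$, and write $\equiv$ for equality modulo the monomials with $P(m)>C$. Let $\omega',\omega''$ be admissible structures with the same $du$ as $\omega$ and sufficiently close to $\omega$.
\begin{enumerate}
\item If $\omega$ is admissible, then $\hol_{\omega'}(x)\equiv\hol_{\omega''}(x)$.
\item If $\omega$ is a wall point and $Q'(\delta)<0<Q''(\delta)$, then $\hol_{\omega'}(x)\equiv U\,\hol_{\omega''}(x)\,U^{-1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may take for $x$ a link $L$ without crossings, so that its heights can be chosen freely. We realize nearby structures by adding to $dt$ a small closed form vanishing near $Z$. By \eqref{eqLength} only segments of length at most some $\ell$ matter. If $\omega$ is admissible and $L$ is generic, these segments and the weights persist under small perturbations. This proves 1.

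For 2, isotope $L$ so that it is transverse to $\Gamma$ and crosses the cylinders along straight arcs, and then fix $\ell$. Let $N$ be a thin neighborhood of the union of $\Gamma$, the cylinders, and the initial parts of length $\ell+1$ of the free prongs at the vertices of $\Gamma$. Choose generic heights such that the arcs of $L$ over $N$ are monotone and occupy disjoint intervals. For $\omega'$ and $\omega''$, the relevant segments outside $N$ are then the same, and those in $N$ are detours.

Fix the part of a state outside $N$, and also its sign in the middle of each passage through a cylinder. On the $i$-th arc, the possible chains are homologous in $\pi^{-1}(N)$ to $\xi_i+a$, where $\xi_i$ is the simplest one and $a$ is a sum of classes $\hat e$. Let $G_i'$ and $G_i''$ be the sums of the terms $q^wX^a$ over these chains, for $\omega'$ and $\omega''$, where $w$ is the part of the writhe internal to the arc. We treat the $\hat e$ as independent classes here, and claim that
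\begin{equation}\label{eqLocal}
G_i'=G_i''\;U_{\xi_i}/U_{-\xi_i}.
\end{equation}
For $\omega'$, a prong which sets out along a saddle connection passes to the left of the zero at its other end. For $\omega''$ it passes to the right. In the matrices below, rows give the sign before the crossing and columns the sign after it, in the order $+,-$ and in the direction of increasing $t$.

\emph{(a) The arc crosses an isolated edge $e$.} It meets one prong from each end of $e$, in opposite orders for $\omega'$ and $\omega''$. Using both detours adds $\hat e$. With $Y=X^{\hat e}$,
\[ G'=\begin{pmatrix}1+Y&1\\1&1\end{pmatrix},\qquad G''=\begin{pmatrix}1&1\\1&1+Y\end{pmatrix}. \]
The number $\hat e\cdot\xi_i$ is $4$ and $-4$ on the diagonal and $0$ off it, so \eqref{eqLocal} holds.

\emph{(b) The arc crosses a free prong.} If its sign does not change, both series are $1$. If it does, a factor $1+X^{\hat e}$ appears when a second prong, arriving along $e$, turns into the free one. For $\omega'$ this happens when $e$ follows the free prong counterclockwise, in which case $\hat e\cdot\xi_i=4$. For $\omega''$ it happens when $e$ precedes it, in which case $\hat e\cdot\xi_i=-4$. A loop does both, and the two factors cancel. Again \eqref{eqLocal} holds.

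\emph{(c) The arc crosses a cylinder $c$.} Choose the chart so that $h$ increases with $t$. The arc enters through an edge $e_1$ of the lower boundary; let $e_2$ be the other edge. Put $Y=X^{\hat c}$ and $Y_j=X^{\hat e_j}$, so that $Y=Y_1Y_2$. If the boundary is a loop, put $Y_1=Y_2=0$ instead.

For $\omega'$ the arc first meets one prong which allows a change from $+$ to $-$. It then meets the successive turns of the prongs which spiral into the cylinder, and these allow a change from $-$ to $+$. Each full turn of such a detour passes over the arc at a point where $s=-$, which gives $q^{-2}$. A further $q^{-2}$ appears when the two detours end at the same zero. For $\omega''$ the roles of the two signs are exchanged and $q^{-2}$ becomes $q^2$. Summing the geometric series, the lower boundary contributes
\[ G'=\begin{pmatrix}\dfrac{1+Y_1}{1-q^{-2}Y}&1\\[10pt]\dfrac{1+Y_2}{1-q^{-2}Y}&1\end{pmatrix},\qquad G''=\begin{pmatrix}1&\dfrac{1+Y_2}{1-q^2Y}\\[10pt]1&\dfrac{1+Y_1}{1-q^2Y}\end{pmatrix}. \]
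Rotating by a half-turn shows that the upper boundary contributes the same expressions with $q$ inverted. Now $\hat c\cdot\xi_i=\pm4$ according to the middle sign, and $\hat e_1\cdot\xi_i$ is as in (a). Hence
\[ G_i'/G_i''=\big((1-q^2Y)(1-q^{-2}Y)\big)^{-\hat c\cdot\xi_i/4}\prod_e(1+X^{\hat e})^{\hat e\cdot\xi_i/4}, \]
where $e$ runs over the boundary edges which are not loops. This is \eqref{eqLocal}.

Finally, let $\xi_i^+$ and $\xi_i^-$ be the sums of the $\xi_j$ above and below the $i$-th arc. By Lemma \ref{lemWrithe}, adding $a$ to $\xi_i$ changes the rest of the writhe by $\frac12\,a\cdot(\xi_i^--\xi_i^+)$. So in the state sum the ratio \eqref{eqLocal} becomes
\[ U_{\xi_i^-+\xi_i-\xi_i^+}\big/U_{\xi_i^--\xi_i-\xi_i^+}. \]
The product over $i$ telescopes to $U_m/U_{-m}$, where $m$ is the class of the state. We conclude by \eqref{eqAd}.
\end{proof}

\section{Relationship with the bracelets basis}\label{secBracelets}

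\subsection{Global functions}

\begin{definition}
A global function is a family $f$ of elements $f_\omega\in\widehat{\mathbb{T}}_\omega$, indexed by the admissible flat structures, with the following properties.
\begin{enumerate}
\item[(G1)] The series $f_\omega$ depends only on the leaves of $\omega$, up to isotopy.
\item[(G2)] The conclusions of Theorem \ref{thWall} hold with $f$ in place of $\hol(x)$.
\item[(G3)] For each simple closed curve $\kappa$ there is a constant $C_\kappa$ such that $m\cdot n_\kappa\geq-C_\kappa$ on the support of every $f_\omega$.
\end{enumerate}
\end{definition}

Condition (G3) says that $f$ has a pole of finite order in the direction of each curve. By section \ref{secHol}, $\hol(x)=(\hol_\omega(x))_\omega$ is a global function for every $x\in\Sk$. We now fix a good $\mathcal{G}$ and write $f_Q$ for admissible $Q\in\mathcal{K}$.

\begin{lemma}\label{lemAsympt}
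Let $f$ be a global function.
\begin{enumerate}
\item The minimum of $P$ on the support of $f_Q$ does not depend on $Q$.
\item For $\gamma\neq\varnothing$, the coefficient of $X^{m_\gamma}$ in $f_Q$ has a constant value $c_\gamma(f)$ for $Q$ near $m_\gamma^\vee$.
\item The value $c_\gamma(f)$ does not depend on $\mathcal{G}$, and it vanishes for all but finitely many $\gamma$.
\item We have $c_\gamma(\hol(T_\beta))=1$ if $\beta=\gamma$, and $0$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
In a convex open subset of $\mathcal{K}$, two admissible points can, after a small perturbation, be joined by a segment along which $\ker Q$ has rank at most one. Conjugation by $U$ does not change the terms of lowest $P$. So 1 follows from (G2).

Put $m=m_\gamma$. By 1, a wall point can affect the coefficient of $X^m$ only if it has a saddle connection shorter than a fixed bound. Over a compact subset of $\mathcal{K}$, such saddle connections have only finitely many classes. Close to $m^\vee$, the only classes among them which can lie in $\ker Q$ are those killed by $m^\vee$. For these walls $\delta\cdot m=0$, and $U$ commutes with all the monomials $X^{m-k\delta}$. This proves 2.

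Write $\gamma=\sum\eta_ic_i$. For $Q$ near $m^\vee$, the curves $c_i$ are the cores of nearly horizontal cylinders whose widths are bounded below. The geodesic of a fixed curve $\kappa$ has bounded length, so it crosses these cylinders at angles bounded away from $0$. As $m_i$ is oriented by $du<0$ and $n_\kappa$ by $dt>0$, all these crossings are negative:
\begin{equation}\label{eqSign}
m_i\cdot n_\kappa=-2\,i(c_i,\kappa).
\end{equation}
Applied to a curve $\kappa$ which crosses $c_i$, this determines the sign in $m_i=\pm n_{c_i}$ from the leaves alone. So $c_\gamma(f)$ is independent of $\mathcal{G}$, by (G1) and Theorem \ref{thCoord}. If $c_\gamma(f)\neq0$, then \eqref{eqSign} and (G3) give $2\,i(\gamma,\kappa)\leq C_\kappa$ for all $\kappa$. This leaves finitely many $\gamma$, which proves 3.

For 4, use the notation of Lemma \ref{lemSupport}. By \eqref{eqSign} we have $m\cdot n\leq0$, with equality only if $i(\beta,\gamma)=0$. So $X^m$ can occur in $\hol(T_\beta)$ only if $\beta$ and $\gamma$ are disjoint, and then only in $\prod_j(X^{k_jn_j}+X^{-k_jn_j})$. By Lemma \ref{lemIndep}, the equation $\sum\eta_im_i=\sum\pm k_jn_j$ forces $\beta=\gamma$, and it then holds for exactly one choice of signs.
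\end{proof}

\subsection{Broken lines}

A \emph{ray} is a pair $(Q,m)\in\mathcal{K}\times\Lambda$ such that $P(m)<0$ and $Q$ is injective on $m^\perp\subset H$. Its points are
\[ Q_s=Q+s\,m^\vee\in\mathcal{K},\qquad s>0. \]
They all agree with $Q$ on $m^\perp$. So each of them is either admissible or a wall point with $\delta\cdot m\neq0$, and only countably many are wall points.

A \emph{successor} of $(Q,m)$ is a pair $(Q_s,m-a)$, where $Q_s$ is a wall point, $a\neq0$ and $F_{m,a}\neq0$. Its weight is $F_{m,a}$. A successor is again a ray, because $P(a)>0$ and $\delta\cdot(m-a)=\delta\cdot m\neq0$.

\begin{definition}
A broken line from $(Q,m)$ to a multicurve $\beta$ is a finite sequence of rays which starts with $(Q,m)$, in which each ray is a successor of the previous one, and whose last exponent is $m_\beta$. Its weight is the product of the weights of these successors.
\end{definition}

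Given a global function $f$, let $\phi(Q,m)$ be the coefficient of $X^m$ in $f_{Q_s}$ for admissible $Q_s$ with $s>0$ small. This is well defined by (G2). We call a successor $(Q_s,m')$ \emph{active} if $\phi(Q_s,m')\neq0$ and $\phi(Q_r,m)\neq0$ for all $0\leq r<s$.

\begin{lemma}\label{lemRecursion}
Let $(Q,m)$ be a ray, with $m=m_\gamma$.
\begin{enumerate}
\item The function $s\mapsto\phi(Q_s,m)$ has finitely many jumps, and equals $c_\gamma(f)$ for large $s$. At a wall point $Q_s$ it drops by $\sum_{a\neq0}F_{m,a}\,\phi(Q_s,m-a)$. Hence
\begin{equation}\label{eqRec}
\phi(Q,m)=c_\gamma(f)+\sum_{\text{successors}}F_{m,a}\,\phi(Q_s,m-a),
\end{equation}
and only finitely many terms are nonzero.
\item There is no infinite chain of active successors.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Rescaling $Q$ does not change the leaves, and $Q_s/(1+s)$ describes the compact segment from $Q$ to $m^\vee$. Only finitely many wall points on it have a saddle connection short enough for $m-a$ to respect the bound of Lemma \ref{lemAsympt}.1. The value for large $s$ is given by Lemma \ref{lemAsympt}.2.

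Along the ray, the derivative of $Q_s(\delta)$ is $\delta\cdot m$. So by (G2) the series just before a wall is obtained from the series just after it by conjugation by $U^\sigma$, where $\sigma=\sgn(\delta\cdot m)$. The formula for the drop is then \eqref{eqHalo}. Here we use that $F_{m-a,a}=F_{m,a}$, and that $(m-a)^\vee$ points to the same side of the wall as $m^\vee$.

2. Such a chain defines a path $Q(s)$ with velocity $m(s)^\vee$, where $m(s)$ lies in the support of $f_{Q(s)}$ whenever $Q(s)$ is admissible. As $P(m(s))$ decreases, $A(Q(s))$ grows at a rate at least $-P(m)>0$.

Let $\kappa$ be a simple closed curve. Near an admissible point we have $i(\mathcal{F}_Q,\kappa)=\frac12Q(n_\kappa)$, since a transverse representative stays transverse. So, outside a countable set, the continuous function $i(\mathcal{F}_{Q(s)},\kappa)$ has derivative $\frac12\,n_\kappa\cdot m(s)\leq\frac12C_\kappa$. It follows that the ratio $i(\mathcal{F}_{Q(s)},\kappa)/A(Q(s))$ is bounded.

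Applying this to a filling system of curves, Theorem \ref{thCoord} shows that $Q(s)/A(Q(s))$ stays in a compact subset of $\mathcal{K}$. There, the lengths of saddle connections are bounded below. So each step of the chain lowers $P(m(s))$ by a definite amount. This contradicts Lemma \ref{lemAsympt}.1.
\end{proof}

Every nonconstant coefficient of $f$ is of the form $\phi(Q,m)$ for some good $\mathcal{G}$. Indeed, let $\omega$ be admissible and $m\neq0$. By (G2) we can perturb $dt$ so that $Q$ is injective on $H$, without changing the coefficient of $X^m$. Then $Q(m)\neq0$. Shearing replaces $P$ by $P-cQ$ and preserves the leaves, so we can arrange that $P(m)<0$ and that $\mathcal{G}$ is good.

\subsection{Theta functions and duality}

\begin{theorem}\label{thTheta}
Let $\beta$ be a multicurve.
\begin{enumerate}
\item For every admissible $\omega$, every coefficient of $\hol_\omega(T_\beta)$ is the character of a finite dimensional representation of $\mathrm{SU}(2)$.
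\item Suppose that $\beta\neq\varnothing$, that $\mathcal{G}$ is good, that $Q$ is injective on $H$ and that $P(m)<0$. The coefficient of $X^m$ in $\hol_\omega(T_\beta)$ is the sum of the weights of the broken lines from $(Q,m)$ to $\beta$, and these are finite in number.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $f=\hol(T_\beta)$.

1. The constant term is $0$ or $1$ by Lemma \ref{lemSupport}, so it suffices to show that $\phi(Q,m)\in\mathbb{L}$ for every ray. Follow the ray until $\phi(Q_s,m)$ first vanishes, or to infinity if it never does. By Lemmas \ref{lemRecursion}.1 and \ref{lemAsympt}.4,
\[ \phi(Q,m)=(0\text{ or }1)+\sum_{\text{active successors}}F_{m,a}\,\phi(Q_s,m-a). \]
The $F_{m,a}$ lie in the semiring $\mathbb{L}$. Lemma \ref{lemRecursion}.2 allows us to conclude by well-founded induction.

2. We now know that all the terms of \eqref{eqRec} have nonnegative coefficients. So if $\phi$ vanishes at a point of a ray, it vanishes on all later successors. In other words, every successor with $\phi\neq0$ is active. By Lemma \ref{lemRecursion} and K\"onig's lemma, the iteration of \eqref{eqRec} stops after finitely many steps. It gives the sum over those broken lines to $\beta$ on all of whose rays $\phi\neq0$. Every broken line to $\beta$ has this property, as one sees from \eqref{eqRec} and positivity, starting from its last ray.
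\end{proof}

\begin{theorem}\label{thDuality}
The map $\hol$ is an isomorphism from $\Sk$ onto the algebra of global functions. Moreover each $\hol_\omega$ is injective.
\end{theorem}
\begin{proof}
By Lemmas \ref{lemAsympt}.4 and \ref{lemSupport}, the coordinates of $x$ in the bracelets basis are the $c_\gamma(\hol(x))$ and the constant term. So $\hol$ is injective. If $\hol_\omega(x)=0$, shear $\omega$ so that $\mathcal{G}$ is good. Lemma \ref{lemAsympt}.1 shows that $\hol(x)$ vanishes on all of $\mathcal{K}$, so $x=0$.

Let $f$ be a global function. By Lemma \ref{lemAsympt}.3 we can subtract $\sum_\gamma c_\gamma(f)\,\hol(T_\gamma)$, and thus assume that all the $c_\gamma(f)$ vanish, for every good $\mathcal{G}$. If $\phi(Q,m)\neq0$ for some ray, then $\phi(Q_s,m)$ must jump, and its first jump provides an active successor. Repeating this gives an infinite chain, which is impossible. Hence every $f_\omega$ is a scalar. By (G2) this scalar is constant on each $\mathcal{K}$, and by (G1) and Theorem \ref{thCoord} it does not depend on $\mathcal{G}$.
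\end{proof}

\begin{corollary}\label{corAtomic}
Let $\mathbb{M}$ be $\mathbb{N}[q^{\pm1}]$ or $\mathbb{L}$. A global function has all its coefficients in $\mathbb{M}$, in every chart, if and only if it is an $\mathbb{M}$-linear combination of bracelets. In particular the bracelets are, up to powers of $q$, the indecomposable universally positive elements.
\end{corollary}
\begin{proof}
One implication is Theorem \ref{thTheta}. For the other, each coordinate in the bracelets basis is a coefficient in some chart.
\end{proof}

\begin{remark}
Write $\hol_\omega(T_\beta)=\sum_m\chi_\beta(m)X^m$, with $Q$ near $m_\gamma^\vee$. The coefficient of $T_\gamma$ in $T_\alpha T_\beta$ is
\[ \sum_{a+b=m_\gamma}q^{a\cdot b/2}\,\chi_\alpha(a)\,\chi_\beta(b),\qquad\chi_\alpha(a),\chi_\beta(b)\in\mathbb{L}. \]
For $\gamma=\varnothing$ the same holds in any chart, with $m_\varnothing=0$. This gives a formula for the structure constants and another proof of their positivity \cite{Pos}.
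\end{remark}

\section{A remark on pseudo-Anosov maps}\label{secPA}

The construction is natural under homeomorphisms of $\Sigma$. Let $\psi$ be a pseudo-Anosov map whose singularities all have three prongs, and let $\omega$ be the flat structure defined by its two invariant foliations. Then $\omega$ is admissible and $\psi$ preserves its leaves. Let $\psi_*$ be the action on $\Lambda$ of the lift of $\psi$ which multiplies $du$ by a positive constant. Then
\[ \hol_\omega(x)=\sum_ma_mX^m\quad\Longrightarrow\quad\hol_\omega(\psi(x))=\sum_ma_mX^{\psi_*m}. \]
So in this chart the action of $\psi$ on the skein algebra is monomial.

We have not treated foliations with singularities of higher order, nor Lie algebras other than $\mathfrak{sl}_2$. In higher rank one would need a replacement for the linear coordinates of Theorem \ref{thCoord}.

\appendix
\section{Appendix: Proof of Theorem \ref{thHol}}

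States and weights involve only the leaves and the orientation of $\Sigma$. If $L_1$ is above $L_2$, no exchange joins them, so Lemma \ref{lemWrithe} gives $\hol(L_1L_2)=\hol(L_1)\hol(L_2)$. It remains to show that, for fixed $m$, the coefficient of $X^m$ is an invariant of framed links which satisfies the skein relations. All the links to be compared have bounded length. So by \eqref{eqLength} this coefficient involves only segments of length at most some fixed $\ell$.

\subsection*{Localization in boxes}

A \emph{box} is a product $B=D\times J$, where $J$ is an interval and $D$ is a thin neighborhood of a compact connected piece of a leaf, bounded by leaves and short transversals. If the leaf is a tripod, the piece contains the zero. The \emph{sides} of $B$ are the faces lying over leaves.

Let $K\subset\Sigma\times\RR$ be a compact immersed curve which has finitely many points at each height and over each compact piece of leaf. Let $p$ be any point. We claim that there is a box $B$ around $p$ such that, for every generic link $L$ in a small neighborhood of $K\cup\{p\}$:
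\begin{itemize}
\item $L$ meets $\partial B$ only in the sides;
\item each segment of length at most $\ell$ is contained in $B$ or disjoint from $B$.
\end{itemize}
Indeed, let $S$ consist of $p$ and the points of $K$ on the leaf of $p$ at the height of $p$. Choose a compact connected piece $I_0$ of this leaf containing $S$ and the zero, if there is one. Let $I_1$ and $I_2$ be its neighborhoods in the leaf of radii $\ell+1$ and $2\ell+2$. Choose $J$ so small that $K\cap(I_2\times J)\subset S$, and then take for $D$ a sufficiently thin neighborhood of $I_1$. A segment of length at most $\ell$ which meets $B$ has an endpoint close to $S$, so it lies in $B$.

Fix the part of a state outside $B$. Two ways of completing it inside $B$, even for links which differ inside $B$, differ by a cycle in $\pi^{-1}(D)$. This cycle is a boundary, since $\pi^{-1}(D)$ consists of one or two disks. So the two completions have the same homology class. By Lemma \ref{lemWrithe} they also have the same contribution from the pieces passing above or below $B$.

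It is therefore enough to study the sum $W$ of the weights of the states of the tangle $L\cap B$, computed inside $B$, for given signs on the boundary.

\subsection*{Rectangular boxes}

Suppose that $B$ contains no zero, and that its sides are $t=t_0$ and $t=t_1$. View the tangle from $u=-\infty$. Its diagram lies in the $(h,t)$-plane, and its crossings are the exchanges. Evaluate this diagram with the matrices of \cite[\S 5]{Fai}, the indices being ordered by increasing height:
\[ \cup^{+-}=q^{1/2},\quad\cup^{-+}=-q^{5/2},\quad\cap_{-+}=q^{-1/2},\quad\cap_{+-}=-q^{-5/2}, \]
a crossing of sign $\epsilon$ being $q^{\epsilon}\,\mathrm{id}+q^{-\epsilon}\,{\cup}\circ{\cap}$. Multiply by $-q^{-3}$ for each cup, and by $-q^3$ for each cap, at which $dh/du<0$. Call the result $\mathcal{Z}$.

Then $\mathcal{Z}$ is the Kauffman bracket invariant of the framed tangle. Indeed, if $dh/du>0$ at all turning points, the framing $\partial_h$ is homotopic to the blackboard framing $-\partial_u$. The extra factors account for the kink which appears when a turning point is brought to this position. We claim that
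\begin{equation}\label{eqRT}
W=q^{b(t_1)-b(t_0)}\,\mathcal{Z},\qquad b(t)=\frac12\sum_{i<j}s_is_j\,\sgn\big((u_i-u_j)(h_i-h_j)\big),
\end{equation}
where the sum is over the points of the tangle at level $t$. Both sides are multiplicative under cutting along a level of $t$, so it suffices to check three kinds of slices.

At a crossing of $L$, we have $\mathcal{Z}=1$ and $b$ jumps by the sign of the crossing.

At a turning point, $b$ jumps by $-\tau/2$. Multiplying the entries above by $q^{-\tau/2}$ gives the two values $1$ and $-q^{2\tau}$ of $\nu$.

At an exchange of sign $\epsilon$, with $u_1<u_2$, there are two kinds of nonzero entries. If both strands keep their signs, then $\mathcal{Z}=q^{\epsilon s_1s_2}$ and $b$ jumps by $-\epsilon s_1s_2$, in agreement with $W=1$. If $(s_1,s_2)$ changes from $(+,-)$ to $(-,+)$, then $\mathcal{Z}=\epsilon q^{-\epsilon}(q^2-q^{-2})$. In that case $b$ jumps by $\epsilon-2\sum_js_j\sgn(h_j-h_1)$, where $j$ runs over the strands between the two. This gives the weight of the exchange together with its contribution to the writhe.

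Thus \eqref{eqRT} holds. As $b(t_0)$ and $b(t_1)$ depend only on the boundary, $W$ is a framed isotopy invariant and satisfies the skein relations.

\subsection*{Boxes around a tripod}

During a generic isotopy, the link meets a tripod at a given height in at most one transverse point, except in the four situations below. For a single transverse arc, $W$ is $1$ on the three allowed pairs of signs and $0$ on the fourth, whatever the position of the arc.

The weights are unchanged if we invert $q$ and reverse $h$, or if we invert $q$ and reverse both $t$ and $s$. So one case of each situation suffices. In the first two, the prong is the negative $u$-axis, and we list the sign of the strand farther from the zero first. A detour then changes $s$ from $+$ to $-$ as $t$ increases.

\begin{enumerate}
\item \emph{A minimum of $t$ with $dh/du>0$ moves down through a prong.} Two new states appear, both with outgoing signs $(-,-)$. A detour on the outer strand has weight $q^2$ and a detour on the inner strand has weight $-q^2$. They cancel.

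\item \emph{An exchange with $\epsilon=1$ moves down through a prong.} Only two entries of $W$ are affected. The entry $(+,-)\to(-,-)$ is $q^2$ before the move and $q^{-2}+(q^2-q^{-2})$ after it. The entry $(+,+)\to(-,+)$ is $q^{-2}+(q^2-q^{-2})$ before the move and $q^2$ after it.

\item \emph{An exchange with $\epsilon=1$, between strands crossing two different prongs, disappears into the zero.} Only the entry in which both strands change sign is affected. Before the move, the two detours give $q^{-2}$ and the exchange gives $q^2-q^{-2}$. After it, the heights at the prongs are reversed and the two detours give $q^2$.

\item \emph{A strand passes through the zero.} Before the move it crosses one prong. After it, it crosses the other two, with one turning point in between. The three allowed pairs of signs are each realized by one state, of weight $1$. The fourth pair is realized by two states: one has two detours and weight $q^{2\tau}$, the other has none and weight $-q^{2\tau}$.
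\end{enumerate}
In all cases $W$ is unchanged.

\subsection*{Conclusion}

Let $(L_r)$ be a generic isotopy between generic links, and take $K=L_r$. Finitely many boxes as above cover $L_r$. By a partition of unity, two generic links close to $L_r$ are related by finitely many small modifications, each supported in one box. So the coefficient of $X^m$ is locally constant along the isotopy, apart from the factors $-q^{\pm3}$ which record the changes of vertical framing. It is therefore an invariant of framed links.

For the skein relations, take for $p$ a point which is not on a tripod, and shrink to $p$ the ball in which the relation takes place. The relation then follows from \eqref{eqRT}. \qed

\end{document}
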